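# Twist Maps with a Hyperbolic Mather Measure are not Open in the Analytic Topology

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every irrational rotation number we construct a standard-like twist map whose Mather measure has an arbitrarily large Lyapunov exponent, although its support is not uniformly hyperbolic. The potential is a trigonometric polynomial of degree five, so this answers a question of Arnaud in the real-analytic category. The map is a limit of maps of the same kind whose Mather measures have zero exponent. Hence positivity of this exponent is not an open property, even in a three-parameter family of trigonometric polynomials.

## 1. Introduction and Results

Let $U$ be a smooth function on $\mathbb T=\mathbb R/\mathbb Z$. Then
$$F_U(x,y)=(x+y+U'(x),\ y+U'(x))$$
is an exact area-preserving twist map of $\mathbb T\times\mathbb R$. Putting $y_j=x_j-x_{j-1}$ identifies its lifted orbits with the solutions of
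$$x_{j+1}+x_{j-1}=\Phi(x_j),\qquad \Phi(x)=2x+U'(x).\tag{1.1}$$
A sequence is *minimizing* if no change of finitely many terms lowers the action $\sum\big(\frac12(x_{j+1}-x_j)^2+U(x_j)\big)$.

Fix an irrational $\alpha$, and let $\mathcal M$ be the set of minimizing sequences with rotation number $\alpha$. The corresponding orbits carry exactly one invariant probability measure $\mu$, the *Mather measure*. Its support is the *Aubry–Mather set*.

A *Jacobi field* along a solution of (1.1) is a solution of $\xi_{j+1}+\xi_{j-1}=\Phi'(x_j)\xi_j$. Its transfer matrices are
$$A(a,b)=A(x_{b-1})\cdots A(x_a),\qquad A(x)=\begin{pmatrix}\Phi'(x)&-1\\1&0\end{pmatrix}.$$
They are conjugate to the derivatives of $F_U^{b-a}$ by a constant matrix. The Lyapunov exponent (LE) of $\mu$ is
$$L(U)=\lim_{m\to\infty}\Lambda_m=\inf_m\Lambda_m,\qquad \Lambda_m=\frac1m\int\log\|A(0,m)\|\,d\mu .$$
We call $\mu$ *hyperbolic* if $L(U)>0$.

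Two situations are well understood. If $\mu$ lies on an invariant curve, then $L(U)=0$ by Arnaud and Berger [AB]. At the other extreme, the Aubry–Mather sets of the standard map at large coupling are uniformly hyperbolic (Goroff [G]). For a generic twist map the same holds on an open and dense set of rotation numbers (Le Calvez [LC]).

Arnaud [A1] characterized both positivity of the LE and uniform hyperbolicity by the shape of the Aubry–Mather set. She asked whether a Mather measure can be hyperbolic without its support being uniformly hyperbolic; see [A1, A2].

For linear quasi-periodic cocycles much more is known. Non-uniformly hyperbolic examples are classical; see for instance Young [Y] and, at the bottom of the spectrum, Bjerklöv [Bj]. The LE is continuous in the analytic topology (Bourgain and Jitomirskaya [BJ]). In the smooth topology, Wang and You showed that it is discontinuous [WY1] and that its positivity is not open [WY2]. These results do not decide the corresponding questions for twist maps, where the cocycle and the orbits that carry it cannot be chosen separately.

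Our main result is the following.

**Theorem 1.** *Let $\alpha$ be any irrational number. There is a trigonometric polynomial $U$ of degree five, with $L(U)$ as large as we please, whose Aubry–Mather set of rotation number $\alpha$ is not uniformly hyperbolic. Moreover, $U$ is a limit of trigonometric polynomials $U_k$ of degree five with $L(U_k)=0$. In particular, the set of potentials with a hyperbolic Mather measure of rotation number $\alpha$ is not open in the analytic topology.*

The examples belong to an explicit family. Put
$$W(x)=\cos^2(2\pi x)\,(1-\cos2\pi x)^2\,(1+\cos 2\pi x),\qquad U_{\mathbf p}(x)=KW(x)+P(\cos2\pi x),$$
where $P$ is a polynomial of degree at most three with $P(-1)=0$. It is determined by the parameter
$$\mathbf p=(\nu_1,\nu_2,t)\in\mathcal P=[-3,3]^2\times[-1,1]$$
through
$$\nu_1=P(1)-P(0),\qquad \nu_2=P(0)-P(-1),\qquad t=\Phi'(0)=2-4\pi^2P'(1).$$
We write $L(\mathbf p)=L(U_{\mathbf p})$. Theorem 1 is contained in the next statement.

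**Theorem 2.** *There is $K_0$ such that, for every $K\ge K_0$ and every irrational $\alpha$, there are parameters $\mathbf p_k\to\mathbf p$ in $\mathcal P$ with the following properties.*

1. *$L(\mathbf p)\ge0.99\log K$, and an orbit in the Aubry–Mather set of $U_{\mathbf p}$ has a bounded nonzero Jacobi field.*
2. *$L(\mathbf p_k)=0$ for every $k$.*

A uniformly hyperbolic set has no nonzero tangent vector with a bounded orbit, so (1) excludes uniform hyperbolicity.

**Remark 1.1.** All these Aubry–Mather sets are Cantor sets, by Lemma 2.1. In the language of the Frenkel–Kontorova model [AMB], the ground state of $U_{\mathbf p}$ has a finite coherence length and no phonon gap.

**Remark 1.2.** There is no conflict with [BJ]. Over the rotation, our cocycle is a Schrödinger cocycle whose potential is a discontinuous function of the phase. We make no claim about the standard map itself.

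The mechanism comes from [WY2]. Suppose the expanded and contracted directions agree at one critical phase. Suppose they also nearly agree on a *platform*, an interval of phases whose length is comparable to the inverse of its return time. Then each visit to the platform cancels a definite part of the growth. Platforms at infinitely many scales force the LE to vanish, while sufficiently short intervals leave it positive.

Wang and You create their platforms by local smooth modifications, which an analytic family does not allow. Here the gaps of the Aubry–Mather set do this work. Orbits that visit the same wells of $U$ for a long time are close, so every interval of phases with a common itinerary through the central well is a potential platform. The parameters $\nu_1,\nu_2$ control the lengths of these intervals at all scales at once. The parameter $t$ maintains a cubic tangency at the critical phase.

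Several tools are borrowed:

- We work near the anti-integrable limit of Aubry and Abramovici [AA].
- The induction over returns to a critical point follows Benedicks–Carleson [BC] and Young [Y].
- Orbit segments are described by their boundary values, as in Hubbard–Oberste-Vorth [HO] and Palis–Yoccoz [PY].
- Lemma A.4 plays the role of the Avalanche Principle [GS].
- The effect of cylinder lengths on uniformity was found, for locally constant cocycles, by Damanik and Lenz [DL].

*More results on related questions.* The Wang–You construction has been extended to Gevrey classes [GWYZ], to more general frequencies [LTY], and to discontinuity in the energy [XZ]. None of these examples is analytic. L. Wang [W] constructed smooth twist maps with nondifferentiable irrational invariant graphs; their LE is zero by [AB]. See also [J] for recent work on Jacobi fields along Aubry–Mather sets. To our knowledge, neither a real-analytic example as in Theorem 1 nor the failure of openness was known.

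## 2. The construction of the itineraries

Throughout, $K$ is large. The positive constants $c\le 1$ and $C$ do not depend on $K$, $\alpha$ or $\mathbf p$.

We use the following facts from Aubry–Mather theory [M], [Ba, §§3–4].

- Every $x\in\mathcal M$ satisfies $|x_j-x_i-(j-i)\alpha|<1$.
- Distinct $x,x'\in\mathcal M$ are strictly ordered: either $x_j<x'_j$ for all $j$, or $x_j>x_j'$ for all $j$.
- There is a strictly increasing, right-continuous $h$ with $h(\theta+1)=h(\theta)+1$ such that $x^\theta=(h(\theta+j\alpha))_j\in\mathcal M$ for all $\theta$. The measure $\mu$ is the image of Lebesgue measure under $\theta\mapsto x^\theta$, and these orbits lie in its support.

Limits of minimizing sequences for converging potentials are minimizing. By uniqueness, $\mu$ is therefore weakly continuous in $\mathbf p$.

Since $U_{\mathbf p}$ is even, the reflection $\bar x_j=-x_{-j}$ preserves $\mathcal M$. We may thus translate $\theta$ so that $h$ is odd at its points of continuity. The reflection of $x^\theta$ is then the left limit of $x^{\theta'}$ at $\theta'=-\theta$.

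The function $W\ge0$ vanishes exactly on $\frac14\mathbb Z$, whose points we call *wells*. The zeros have order four at the integers and order two elsewhere. Let $\Omega(s)$ be the open complex disc of center $s$ and radius $\rho$, where $\rho\le\frac1{16}$ is a small fixed number, and put $r=K^{-1/8}$. For large $K$:

- $|\Phi'|,|\Phi''|\le CK$ on $\mathbb R$ and on all these discs;
- $|\Phi'/(KW''(s))-1|\le\frac13$ on $\Omega(s)$ for $s\in\frac14\mathbb Z\setminus\mathbb Z$;
- $\Phi$ is odd, and $\Phi'''\ge cK$ on $[-\rho,\rho]$.

**Lemma 2.1.** *If $x\in\mathcal M$, each $x_j$ lies within $r/2$ of a well $s_j$. Moreover $U(s_j)<U(s)+3$ for every well $s$.*

*Proof.* We have $|x_{j+1}-2x_j+x_{j-1}|<2$. Moving $x_j$ by at most $\frac12$ thus raises the quadratic part of the action by less than $2$. Hence $U(x_j)\le\min U+2$.

This gives $KW(x_j)\le C$, so $|x_j-s_j|\le CK^{-1/4}$. Finally, $U(s_j)\le U(x_j)+CK^{-1/4}$. ∎

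We call $(s_j)$ the *word* of $x$. Let $\mu_0,\mu_1,\mu_2$ be the $\mu$-masses of the $r$-neighborhoods of $0$, of $\pm\frac14$, and of $\frac12$ in $\mathbb T$. They are continuous in $\mathbf p$. Put
$$\Theta(\mathbf p)=(\theta_1,\theta_2)=\left(\tfrac12\mu_0,\ \tfrac12(\mu_0+\mu_1)\right),\qquad \mathcal P(\Theta)=\{\mathbf p:\Theta(\mathbf p)=\Theta\}.$$
Since $h$ is odd and increasing, the word of $x^\theta$ is $s_j=\sigma(\theta+j\alpha)$. Here $\sigma(\theta+1)=\sigma(\theta)+1$ and
$$\sigma=0,\ \tfrac14,\ \tfrac12,\ \tfrac34\quad\text{on}\quad[-\theta_1,\theta_1),\ [\theta_1,\theta_2),\ [\theta_2,1-\theta_2),\ [1-\theta_2,1-\theta_1).$$
So these words depend on $\mathbf p$ only through $\Theta$. The word of $x^0$ is called *central*.

The next lemma is a quantitative version of Furman's uniform upper bound [F]. For $m\ge1$ and $o\in\mathbb Z/m\mathbb Z$, let $S_o(a,b)$ be the sum of $\log\|A(g,g+m)\|$ over all $g\equiv o$ with $[g,g+m]\subset[a,b]$.

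**Lemma 2.2.** *Let $x$ be some $x^\theta$ or a limit of such sequences. If $b-a$ exceeds a bound depending only on $\alpha,K,m$, then*
$$\min_oS_o(a,b)\le(\Lambda_m+\tfrac1m)(b-a),\qquad \max_oS_o(a,b)\ge(\Lambda_m-\tfrac1m)(b-a).$$
*Consequently there is $C_m=C_m(\alpha,K)$ such that, for all $a<b$,*
$$\|A(a,b)\|\le C_m\,e^{(\Lambda_m+1/m)(b-a)}.\tag{2.1}$$

*Proof.* Let $\varphi(\theta)=\frac1m\log\|A(0,m)\|$, computed along $x^\theta$. Since $h$ is monotone, the variation of $\varphi$ on $\mathbb T$ is bounded in terms of $K$ and $m$.

The mean of $S_o$ over $o$ equals $\sum_{g=a}^{b-m}\varphi(\theta+g\alpha)$. By Koksma's inequality this is $(\Lambda_m+o(1))(b-a)$, uniformly in $\theta$ and $\mathbf p$. Both inequalities follow, and they pass to limits. Submultiplicativity gives (2.1). ∎

A site $j$ is *critical* if $s_j\in\mathbb Z$. Its *depth* is
$$n(j)=\min\{i\ge1:\ s_{j+i}+s_{j-i}\ne2s_j\}\in\mathbb N\cup\{\infty\}.$$
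For $0<\theta_1<\theta_2<\frac12$ and $i\ge0$, put $d_i=\operatorname{dist}(i\alpha,\{\pm\theta_1,\pm\theta_2\}+\mathbb Z)$.

Let $N(l,n)\ge10^4\,16^l(n+1)$ be a function, to be fixed in the Iterative Lemma. Let $0<\delta_l\le10^{-3}$ for $l\ge1$. We call $\Theta$ *admissible of type $(\delta_l)$* if there are integers $0=n_0<n_1<\cdots$ and $Q_1,Q_2,\dots$ satisfying the conditions below, where $e_l=d_{n_{l-1}}$ and $\|\cdot\|_{\mathbb T}$ is the distance to $\mathbb Z$.

- (a) The strict record minima of $(d_i)_{i\ge0}$ occur exactly at $n_0,n_1,\dots$
- (b) $\|i\alpha\|_{\mathbb T}>2e_l$ for $0<i<Q_l$.
- (c) $n_l\le\delta_lQ_l$ and $2e_l\ge\delta_l/(40n_l)$.
- (d) $n_{l+1}\ge N(l,n_l)$ for all $l\ge0$.

By (a), every $d_i$ is positive.

**Proposition 2.1.** *For every type there is an admissible $\Theta$ with the following property. For every second type that agrees with the first for $l\le k$, there is an admissible $\Theta'$ of the second type with the same $n_1,\dots,n_k$ and with $|\Theta'-\Theta|\le1/n_k$.*

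*Proof.* Start from $(0,\frac14)$. Before step $l$, one coordinate equals $n_{l-1}\alpha$ modulo $1$.

Take a large continued fraction denominator $Q_l$ of $\alpha$, and put $\beta_l=\min_{0<i<Q_l}\|i\alpha\|_{\mathbb T}$. Then $\frac1{2Q_l}<\beta_l<\frac1{Q_l}$. Add $\beta_l/10$ to the coordinate just mentioned. Move the other coordinate to a point equal to $n_l\alpha$ modulo $1$, with $n_l\in[\delta_lQ_l/2,\delta_lQ_l]$.

These multiples of $\alpha$ become dense as $Q_l\to\infty$. So we can arrange that (d) holds, that $\beta_l\le\beta_{l-1}/100$, and that both displacements are at most $\beta_{l-1}/200$. Here $\beta_0=1$.

The process converges to some $\Theta$ with $0<\theta_1<\theta_2<\frac12$. Modulo $1$, one coordinate of $\Theta$ is within $\beta_l/100$ of $n_l\alpha$, and the other is within $\beta_l/100$ of $n_{l-1}\alpha+\beta_l/10$. Hence
$$0.09\beta_l\le d_{n_{l-1}}\le0.11\beta_l,\qquad d_i\ge\beta_l/2\quad\text{for all other } 0\le i<n_l .$$
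This gives (a), (b) and (c). To obtain $\Theta'$, keep the first $k$ steps and continue with the second type. ∎

From now on $\Theta$ is admissible. A *window* is an integer interval $[a,b]$ with $b-a\ge2$. It is *good* for a word if every critical site $j\in(a,b)$ is at distance at least $100\,n(j)$ from both $a$ and $b$. The endpoints may be critical. Goodness depends only on the letters in the window.

**Lemma 2.3.** *The words $\sigma(\theta+j\alpha)$ have the following properties.*

1. *Every critical site has depth $n_l$ for some $l\ge1$, or infinite depth. We say it has level $l$, or level $\infty$. Two critical sites of level at least $l$ are at least $Q_l\ge1000n_l$ apart.*
2. *Any $1000n_l+1$ consecutive integers contain an $l$-cut, that is, an integer at distance at least $100n_k$ from every critical site of level $k$, for all $k\le l$.*
3. *The central word satisfies $s_{-j}=-s_j$. If $|\theta|<e_{l+1}$, the word of $x^\theta$ agrees with it for $|j|<n_{l+1}$.*
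4. *There is $b_l\in[n_{l+1}/2,n_{l+1})$ such that $[0,b_l]$ is good for the central word and its interior critical sites have level at most $l$.*

*Proof.* (1) Let the site have phase $\phi\in[-\theta_1,\theta_1)$ modulo $1$. By the symmetry of $\sigma$, its depth is the first $i\ge1$ with $d_i\le\phi$ if $\phi\ge0$. If $\phi<0$, it is the first $i\ge1$ with $d_i<|\phi|$. In both cases such an $i$ is a strict record. Level at least $l$ implies $|\phi|\le e_l$, so (b) gives the separation.

(2) The forbidden zones of level $k$ have fewer than $200n_k$ points, and their centers are at least $1000n_k$ apart. An interval of $1000n_k+1$ integers meets at most two of them. It therefore contains $200n_k\ge1000n_{k-1}+1$ consecutive integers that avoid them. Descend from $k=l$ to $k=1$.

(3) The point $j\alpha$ is at distance $d_{|j|}>0$ from the jumps of $\sigma$, and $d_{|j|}\ge e_{l+1}$ for $|j|<n_{l+1}$.

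(4) The site $0$ has level $\infty$. By (1), a critical site $j\in(0,n_{l+1})$ has some level $k\le l$ and satisfies $j\ge1000n_k$. Take an $l$-cut for $b_l$. ∎

The *level of a good window* is the largest level of its interior critical sites, or $0$ if there are none.

## 3. The construction of the critical parameters

Fix $\mathbf p$ and the word $(s_j)$ of an element of $\mathcal M$. A window $[a,b]$ is *regular* if there is a holomorphic map $X=(X_j)_{a\le j\le b}$ on $\Omega(s_a)\times\Omega(s_b)$, real at real points, with these properties.

- (R1) $X_a(u,v)=u$, $X_b(u,v)=v$, and $X$ solves (1.1) for $a<j<b$.
- (R2) $|X_j-s_j|\le r$ for $a<j<b$.
- (R3) Every $x\in\mathcal M$ with the same word on $[a,b]$ equals $X(x_a,x_b)$ there.

This map is unique by Lemma A.1. The *width* of the window is
$$w(a,b)=\sup|\partial_vX_{a+1}|.$$
By the same lemma, $\|A(a,b)\|\ge1/w(a,b)$ along every $x$ as in (R3).

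The construction rests on the following lemma, which is proved in Appendix B.

**Iterative Lemma.** *The function $N$ can be chosen, depending only on $\alpha$ and $K$, so that the following holds. Let $\Theta$ be admissible and $\mathbf p\in\mathcal P(\Theta)$. Let $[a,b]$ be a good window of level at most $l$ for the word of some $x^\theta$. Then $[a,b]$ is regular, and*

- $(1)_l$ $\ w(a,b)\le\exp(-8^{-l}(b-a))$;
- $(2)_l$ $\ w(a,b)\le(cK)^{-(b-a-1)}K^{4\sum n(j)}$, *where the sum is over the critical sites in $(a,b)$;*
- $(3)_l$ $\ w(a,b)\le\exp(-L(\mathbf p)(b-a)/3)$ *if $b-a\ge n_{l+1}/2$.*

**Corollary 3.1.** *If $\Theta$ has type $(\delta_l)$ with $\sum\delta_l\le10^{-3}$, then $L(\mathbf p)\ge0.99\log K$ for all $\mathbf p\in\mathcal P(\Theta)$.*

*Proof.* The central word has at most $b_l/Q_k$ sites of level $k$ in $(0,b_l)$. So $\sum n(j)\le b_l\sum\delta_k$. By $(2)_l$, along $x^0$ we have
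$$\liminf_{l\to\infty}\frac1{b_l}\log\|A(0,b_l)\|\ge\log(cK)-0.004\log K\ge0.99\log K.$$
By (2.1) the left side is at most $\Lambda_m+1/m$ for every $m$. Let $m\to\infty$. ∎

We now construct the stable curve of the central word. Let $\mathbf p\in\mathcal P(\Theta)$ with $\Theta$ admissible. Write $X^b$ for the map of a good central window $[0,b]$.

If $b<b'$, Lemma A.1 gives $X_1^{b'}(y,v)=X_1^b(y,X_b^{b'}(y,v))$. Also $w(0,b_l)\to0$, by $(1)_l$ and (d). Hence $X_1^{b_l}(y,s_{b_l})$ converges uniformly on $\Omega(0)$ to a holomorphic function $R(y)$, and
$$|R(y)-X_1^b(y,v)|\le w(0,b)\quad\text{for every good central window } [0,b].\tag{3.1}$$

Let $Z_j(y)$, $j\ge0$, solve (1.1) with $Z_0=y$ and $Z_1=R(y)$. Then $|Z_j-s_j|\le r$ for $j\ge1$. Cauchy's estimates give $|Z_j'(0)|\le1$, and $|R'|,|R'''|\le\frac14$ on $[-\rho/2,\rho/2]$. The function
$$\Psi(y)=\Phi(y)-R(y)+R(-y)$$
is therefore odd, with $\Psi'''\ge3$ on that interval. We call $\mathbf p$ *critical* if $\Psi'(0)=0$, that is, if $t=2R'(0)$.

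**Lemma 3.1.** *Let $\mathbf p$ be critical. Then $x^0$ has a Jacobi field with $\xi_0=1$ and $|\xi_j|\le1$ for all $j$. Moreover, if $|\theta|<e_{l+1}$, then*
$$|x_0^\theta-x_0^0|,\ |x_1^\theta-x_1^0|\le3\,w(0,b_l)^{1/3}.\tag{3.2}$$

*Proof.* Put $x=x^\theta$ and $w=w(0,b_l)$. Both $x$ and $\bar x$ have the central word on $[0,b_l]$. By (R3) and (3.1),
$$|x_1-R(x_0)|\le w,\qquad|x_{-1}+R(-x_0)|\le w.$$
Equation (1.1) at $j=0$ gives $|\Psi(x_0)|\le2w$. Since $|\Psi(y)|\ge|y|^3/2$, we get $|x_0|\le2w^{1/3}$ and $|x_1-R(0)|\le3w^{1/3}$.

For $\theta=0$ this holds for every $l$. So $x_0^0=0$ and $x^0_{\pm j}=\pm Z_j(0)$ for $j\ge0$, and (3.2) follows.

The sequence $\xi_j=Z_{|j|}'(0)$ satisfies the Jacobi equation for $j\ne0$, because $\Phi'$ is even. At $j=0$ that equation reads $t=2R'(0)$. ∎

**Lemma 3.2.** *Let $\mathbf p_k\to\mathbf p$, where $\Theta(\mathbf p_k)$ and $\Theta(\mathbf p)$ are admissible and have the same $n_1,\dots,n_k$. Then $R'_{\mathbf p_k}(0)\to R'_{\mathbf p}(0)$.*

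*Proof.* Fix $l$, and let $b=b_l$ belong to $\Theta(\mathbf p)$. For large $k$ the central words agree on $[0,b]$. This window is then good of level at most $l$ for all of them.

The maps $X^b_{\mathbf p_k}$ form a normal family. Any limit is a holomorphic family of solutions for $\mathbf p$. It passes through a limit of the sequences $x^0(\mathbf p_k)$, which is minimizing for $\mathbf p$ and has the same word on $[0,b]$. By (R3) and Lemma A.1, the limit is $X^b_{\mathbf p}$.

By (3.1) and $(1)_l$, these maps approximate $R_{\mathbf p_k}$ and $R_{\mathbf p}$ within $\exp(-8^{-l}b_l)$. Let $l\to\infty$ and use Cauchy's estimate. ∎

**Proposition 3.1.** *For every admissible $\Theta$, the set $\mathcal P(\Theta)$ contains a critical parameter.*

*Proof.* Let $\mu_0^*,\mu_1^*,\mu_2^*>0$ be the masses corresponding to $\Theta$, and put
$$f_1=\mu_0\mu_1^*-\mu_1\mu_0^*,\qquad f_2=\mu_1\mu_2^*-\mu_2\mu_1^*.$$
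The common zero set of these continuous functions is $\mathcal P(\Theta)$.

By Lemma 2.1, $\mu_0=0$ when $\nu_1=3$, and $\mu_1=0$ when $\nu_1=-3$. Thus $f_1\le0$ on the first face and $f_1\ge0$ on the second. In the same way, $f_2$ has opposite weak signs on the faces $\nu_2=\pm3$.

By Lemma 3.2, $R'(0)$ is continuous on the closed set $\mathcal P(\Theta)$. Extend it to a continuous function $g:\mathcal P\to[-\frac14,\frac14]$. Then $f_3=t-2g$ has opposite signs on the faces $t=\pm1$. By the Poincaré–Miranda theorem, $f_1,f_2,f_3$ have a common zero. ∎

## 4. The construction of $\mathbf p_k$ and the proof of Theorem 2

The next proposition is the platform argument of [WY2].

**Proposition 4.1.** *Let $\Theta$ be admissible with $\delta_l=10^{-3}$ for all large $l$. Then $L(\mathbf p)=0$ for every critical $\mathbf p\in\mathcal P(\Theta)$.*

*Proof.* Suppose that $L=L(\mathbf p)>0$, and note that $L\le2\log K$. Fix $\varepsilon>0$. By (2.1),
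$$\|A(a,b)\|\le C_\varepsilon e^{(L+\varepsilon)(b-a)}$$
along all $x^\theta$. For large $l$ put
$$n=n_{l+1},\qquad e=e_{l+1},\qquad H=\left\lfloor\frac{Ln}{100\log K}\right\rfloor .$$

*Step 1. Cancellation on the platform.* Let $|\theta|<e$. By (3.2) and $(3)_l$, the initial values of $x^\theta$ and $x^0$ differ by at most $3\exp(-Ln/18)$.

The recurrence and the matrix $A(x)$ have Lipschitz constants at most $CK$, and $\|A(x)\|\le CK$. So the matrices $M_+=A(0,H)$ and $M_-=A(-H,0)$ along $x^\theta$ differ from those along $x^0$ by at most
$$3K^{5H}\exp(-Ln/18)\le1.$$
The same bound holds for their inverses, since they lie in $SL(2,\mathbb R)$.

Let $z$ be the unit vector in the direction $(\xi_0,\xi_{-1})$, with $\xi$ from Lemma 3.1. Then $|M_+z|\le3$ and $|M_-^{-1}z|\le3$. Let $z_\perp$ be a unit vector orthogonal to $z$. Since $\det M_-=1$, we have $|M_-^{T}z_\perp|=|M_-^{-1}z|$. Inserting $I=zz^T+z_\perp z_\perp^T$ between the two matrices gives
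$$\|A(-H,H)\|\le3\|M_-\|+3\|M_+\|\le6C_\varepsilon e^{(L+\varepsilon)H}.$$
Thus a stretch of length $2H$ produces only the growth allowed for length $H$.

*Step 2. The upper bound.* Every orbit of the rotation visits $(-e,e)$ with frequency $2e$. Successive visits are at least $1000n>2H$ apart. Split a long product into the stretches of Step 1 and the stretches between them. This gives
$$L\le(L+\varepsilon)(1-2eH)+2e\log(6C_\varepsilon^2).$$
As $l\to\infty$ we have $e\to0$. By (c), $\liminf 2eH\ge\eta$, where $\eta=L/(4\cdot10^6\log K)$. Hence $L\le(L+\varepsilon)(1-\eta)$ for every $\varepsilon>0$, which is impossible. ∎

*Proof of Theorem 2.* Let $\Theta$ be given by Proposition 2.1 for the type $\delta_l=10^{-3}2^{-l}$. For each $k$, keep these $\delta_l$ for $l\le k$ and put $\delta_l=10^{-3}$ for $l>k$. Proposition 2.1 gives admissible pairs $\Theta^k\to\Theta$ of these types, with the same $n_1,\dots,n_k$ as $\Theta$.

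By Proposition 3.1, choose a critical $\mathbf p_k\in\mathcal P(\Theta^k)$. By Proposition 4.1, $L(\mathbf p_k)=0$.

Pass to a subsequence such that $\mathbf p_k\to\mathbf p$. By continuity, $\mathbf p\in\mathcal P(\Theta)$, so $L(\mathbf p)\ge0.99\log K$ by Corollary 3.1. By Lemma 3.2, $\mathbf p$ is critical, and Lemma 3.1 provides the bounded Jacobi field. ∎

## Appendix A. Concatenation of regular windows

**Lemma A.1.** *Let $[a,b]$ be regular, and put $f=\partial_vX_{a+1}$.*

1. *$f$ has no zeros and equals $\partial_uX_{b-1}$. Every Jacobi field along $X(u,v)$ satisfies $\xi_j=\partial_uX_j\,\xi_a+\partial_vX_j\,\xi_b$.*
2. *Let $Z$ be a holomorphic family of solutions on $[a,b]$ over a connected domain, with $Z_a\in\Omega(s_a)$ and $Z_b\in\Omega(s_b)$. If $Z=X(Z_a,Z_b)$ at one point, this holds everywhere.*
3. *Along $x\in\mathcal M$ as in (R3), $\|A(a,b)\|\ge1/|f(x_a,x_b)|$. If $w(a,b)\le1$, then also $\|A(a,b)\|\le CK/|f(x_a,x_b)|$.*

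*Proof.* (1) The Jacobi fields $\partial_uX$ and $\partial_vX$ have boundary values $(1,0)$ and $(0,1)$, so they form a basis. If $f$ vanished at a point, $\partial_vX$ would vanish at two consecutive sites, and hence at $b$. The identity $f=\partial_uX_{b-1}$ is the constancy of the Wronskian.

(2) A solution is determined by $(x_a,x_{a+1})$. Since $f\ne0$, the map $(u,v)\mapsto(u,X_{a+1}(u,v))$ is locally invertible. So the identity holds near the given point, and then everywhere by analytic continuation.

(3) The field with $\xi_a=0$ and $\xi_{a+1}=1$ has $\xi_b=1/f$. This gives the lower bound. For the upper bound, write
$$\xi_b=\frac{\xi_{a+1}-\partial_uX_{a+1}\,\xi_a}{f},\qquad \xi_{b-1}=f\xi_a+\partial_vX_{b-1}\,\xi_b.$$
The two partial derivatives have modulus at most $1$, by (R2) and Cauchy's estimate. ∎

**Lemma A.2.** *A window without interior critical sites is regular, and $w(a,b)\le(cK)^{-(b-a-1)}$.*

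*Proof.* Fix $X_a=u$ and $X_b=v$. On the polydisc $|X_j-s_j|\le r$, $a<j<b$, consider the map
$$X_j\mapsto X_j-\frac{\Phi(X_j)-X_{j-1}-X_{j+1}}{KW''(s_j)}.$$
It is a $\frac12$-contraction in the sup norm, and it moves the center by at most $C/K\le r/2$. Its unique fixed point is holomorphic in $(u,v)$ and satisfies (R1)–(R3).

For $\xi=\partial_vX$ we have $\xi_a=0$. By induction, $|\xi_{j+1}|\ge cK|\xi_j|$ for $a<j<b$. Since $\xi_b=1$, the bound follows. ∎

The next lemma crosses a critical site. By translation we may assume that this site is $0$ and that $s_0=0$.

**Lemma A.3.** *Let $x\in\mathcal M$ have $s_0=0$, and let the depth $n=n(0)$ satisfy $n<\min(-a,b)$. Suppose that $[a,0]$ and $[0,b]$ are regular. Suppose also that $0<\gamma\le K^{-2}$ satisfies:*

- *(i) $w(a,0)\le\gamma^4$ and $w(0,b)\le\gamma^4$;*
- *(ii) if $\hat x\in\{x,\bar x\}$ and $Z$ is a real solution of (1.1) with $Z_0=\hat x_0$ and $|Z_1-\hat x_1|<\gamma$, then $|Z_n-\hat x_n|<\frac18$.*

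*Then $[a,b]$ is regular, and $w(a,b)\le2\gamma^{-1}w(a,0)\,w(0,b)$.*

*Proof.* The sequences $x$ and $\bar x$ are distinct elements of $\mathcal M$. Reflection preserves regularity and widths, so we may assume $x>\bar x$. Then $y_0:=x_0>0$ and $s_n>-s_{-n}$.

Let $X^-(u,y)$ and $X^+(y,v)$ be the maps of the two windows. We must solve the equation at site $0$:
$$G(y,u,v):=\Phi(y)-X_1^+(y,v)-X_{-1}^-(u,y)=0.$$
Suppressing $(u,v)$, put
$$\psi(y)=\Phi(y)-X_1^+(y,v)+X_1^+(-y,v),\qquad D(y)=X_1^+(y,v)+X^-_{-1}(u,-y).$$
Then $G=\psi(y)-D(-y)$.

*Step 1. $D$ has no zeros.* The sequences $X_i^+(y,v)$ and $-X_{-i}^-(u,-y)$ both solve (1.1). They agree at $i=0$ and differ by $D(y)$ at $i=1$. At $i=n$ they lie near different wells. Hence $D(y)\ne0$.

Also $|D|\le4$, so $\log(5/|D|)$ is a positive harmonic function of $y\in\Omega(0)$. The gradient estimate for such functions gives
$$|D'(y)|\le C|D(y)|\log\frac5{|D(y)|}\le C|D(y)|^{5/6}\qquad(|y|\le\rho/2).\tag{A.1}$$

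*Step 2. $D$ is positive at real points.* Let $(u,v)=(x_a,x_b)$, and put $Z^\tau=X^+(\tau,x_b)$ for $-y_0\le\tau\le y_0$. We have $Z^{y_0}=x>\bar x$. For $\tau>-y_0$, the inequality $Z^\tau_i>\bar x_i$ holds at $i=0$ and at $i=n$.

Decrease $\tau$. At a first contact with $\bar x$ at some $0<i<n$, equation (1.1) would force equality at $i\pm1$, and hence on all of $[0,n]$. So there is no contact for $\tau>-y_0$.

Therefore $D_0:=D(-y_0)=Z_1^{-y_0}-\bar x_1\ge0$. By Step 1 and connectedness, $D>0$ at all real points. Since $Z_0^{-y_0}=\bar x_0$ and $|Z_n^{-y_0}-\bar x_n|\ge\frac18$, hypothesis (ii) gives $D_0\ge\gamma$.

*Step 3. Transversality.* Let $(u,v)$ be real. Then $\psi$ is odd, and $\psi'''\ge3$ on $[-r,r]$ by (R2) and Cauchy's estimate. Thus, for $0<y\le r$,
$$y\psi'(y)-\psi(y)=\int_0^y\zeta\,\psi''(\zeta)\,d\zeta\ge y^3.$$
Suppose $y\in(0,r]$ is a zero of $G$, and put $d=D(-y)=\psi(y)>0$. The weighted arithmetic–geometric mean inequality gives $d/y+y^2\ge d^{5/6}y^{-1/2}$. Together with (A.1), this yields
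$$\partial_yG\ge\frac dy+y^2-Cd^{5/6}\ge(1-C\sqrt r)\Big(\frac dy+y^2\Big)\ge d.$$
The derivative is positive at every such zero, so $G(\cdot,u,v)$ has at most one zero in $(0,r]$.

At the point $(y_0,x_a,x_b)$ we get $G_0':=\partial_yG\ge\gamma$. Moreover $\gamma\le\psi(y_0)\le CKy_0$, so $y_0\ge2\gamma^2$.

*Step 4. The solution.* By Lemma A.1(1), $|\partial_uG|\le w(a,0)$ and $|\partial_vG|\le w(0,b)$. Also $|\partial_y^2G|\le CK$ for $|y|\le\rho/2$. Hence, for $|y-y_0|\le\gamma^2$ and all complex $(u,v)$ in the bidisc,
$$|G-G_0'\,(y-y_0)|\le CK\gamma^4<\gamma^3,\qquad|\partial_yG-G_0'|\le CK\gamma^2\le\gamma/2.$$
By Rouché's theorem, $G$ has exactly one zero $Y(u,v)$ in this disc. It is holomorphic and satisfies $|Y|\le r$. At real points it is real and positive.

Concatenating $X^-(u,Y)$ and $X^+(Y,v)$ gives a map $X$ with (R1) and (R2).

To check (R3), let $x'\in\mathcal M$ have the same word on $[a,b]$. Then $x'_n>\bar x'_n$, so $x'>\bar x'$ and $x'_0\in(0,r]$. By (R3) for the two halves, $x_0'$ is a zero of $G(\cdot,x'_a,x'_b)$. Step 3 gives $x_0'=Y(x'_a,x'_b)$.

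Finally,
$$\partial_vX_{a+1}=\partial_yX^-_{a+1}\cdot\frac{\partial_vX_1^+}{\partial_yG},$$
and $|\partial_yG|\ge\gamma/2$. This gives the bound on the width. ∎

**Lemma A.4.** *Let $a=\tau_0<\tau_1<\dots<\tau_q=b$, where $\tau_1,\dots,\tau_{q-1}$ are noncritical. Suppose that $[a,b]$ is regular and that each $[\tau_i,\tau_{i+1}]$ is regular of width at most $1$. Then, along any $x\in\mathcal M$ with the given word,*
$$\log\frac1{w(a,b)}\ge\frac12\sum_{i=1}^{q-2}\log\frac{\|A(\tau_i,\tau_{i+1})\|}{CK}.$$

*Proof.* Fix $(u,v)$ and put $\xi=\partial_vX$. By Lemma A.1(2), on each block $X$ is given by the map of that block. Let $f_i$ be the function $f$ of the $i$-th block, evaluated at $(X_{\tau_i},X_{\tau_{i+1}})$.

By Lemma A.1(1), the Jacobi equation at $\tau_i$ reads
$$\kappa_i\,\xi_{\tau_i}=f_{i-1}\,\xi_{\tau_{i-1}}+f_i\,\xi_{\tau_{i+1}}.$$
Here $\kappa_i$ is $\Phi'(X_{\tau_i})$ minus two partial derivatives. Each of them has modulus at most $1$, by (R2) and Cauchy's estimate. So $|\kappa_i|\ge2$.

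Starting from $\xi_a=0$, induction gives $|\xi_{\tau_i}|\le|f_i|\,|\xi_{\tau_{i+1}}|$. Since $\xi_{a+1}=f_0\xi_{\tau_1}$ and $\xi_b=1$, we obtain $|\xi_{a+1}|\le\prod_i|f_i|$.

On the bidisc of a block, $\log(1/|f|)$ is nonnegative and pluriharmonic. For $1\le i\le q-2$, the points $(X_{\tau_i},X_{\tau_{i+1}})$ and $(x_{\tau_i},x_{\tau_{i+1}})$ are both within $r$ of the center in each coordinate. By Harnack's inequality, the value at the first point is at least half the value at the second. Now apply Lemma A.1(3). ∎

## Appendix B. Proof of the Iterative Lemma

For $l=0$, regularity, $(1)_0$ and $(2)_0$ follow from Lemma A.2. Assume that regularity, $(1)_l$ and $(2)_l$ hold for good windows of level at most $l$. We choose $N(l,n_l)$, prove $(3)_l$, and then pass to level $l+1$.

*Step 1. The choice of scales.* Choose $m>10^4(n_l+1)$ such that
$$\frac{(2000n_l+10)\log(CK)}m\le\frac{8^{-l}}{100}.\tag{B.1}$$
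Put $\Lambda=\Lambda_m$ and $n=n_{l+1}$. Below, "$n$ large" always means larger than a bound depending only on $\alpha,K,l,n_l$. The largest of these finitely many bounds defines $N(l,n_l)$.

Apply $(1)_l$ and (2.1) to the central window $[0,b_l]$:
$$\exp(8^{-l}b_l)\le\|A(0,b_l)\|\le C_m\,e^{(\Lambda+1/m)b_l}.$$
Since $b_l\ge n/2$, for $n$ large we obtain
$$8^{-l}/2\le\Lambda\le\log(CK).\tag{B.2}$$

*Step 2. Long windows of level at most $l$.* Let $[a,b]$ be good of level at most $l$, with $b-a\ge n/2$. By Lemma 2.2, choose $o$ with $S_o(a,b)\ge(\Lambda-1/m)(b-a)$.

Move each point of $[a+m,b-m]$ that is congruent to $o$ modulo $m$ to an $l$-cut, by at most $1000n_l$. These cuts are noncritical, and they divide $[a,b]$ into good windows of level at most $l$.

Moving its endpoints changes the logarithm of the norm of a block by at most $2000n_l\log(CK)$. Lemma A.4 therefore gives
$$2\log\frac1{w(a,b)}\ge\Big(\Lambda-\frac1m\Big)(b-a)-\frac{b-a}m(2000n_l+1)\log(CK)-4m\log(CK).$$
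By (B.1) and (B.2), for $n$ large,
$$w(a,b)\le e^{-\Lambda(b-a)/3}.\tag{B.3}$$
Since $\Lambda\ge L(\mathbf p)$, this proves $(3)_l$.

*Step 3. The separation of nearby solutions.* Put $\gamma=e^{-2\Lambda n}$. For $n$ large, (B.2) gives
$$\gamma\le K^{-2},\qquad 2/\gamma\le e^{3\Lambda n},\qquad 2/\gamma\le K^{3n}.$$
We check hypothesis (ii) of Lemma A.3 at a critical site of level $l+1$, translated to $0$. Both $x$ and $\bar x$ are covered by Lemma 2.2. Let $\hat x$ be one of them.

There is $\eta=\eta(K,m)\in(0,\frac18)$ with the following property. If a real solution is within $\eta$ of $\hat x$ at time $g$, measured on pairs of consecutive values, then over $[g,g+m]$ this distance grows by a factor of at most $2\|A(g,g+m)\|$. This is Taylor's formula, together with $\|A(g,g+m)\|\ge1$.

Choose the offset $o$ that minimizes $S_o(1,n)$. The product of these factors over the blocks in $[1,n]$ is at most $e^{(\Lambda+2/m)n}$. The two incomplete blocks contribute at most $(CK)^{2m}$.

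For $n$ large,
$$\gamma\,(CK)^{2m}e^{(\Lambda+2/m)n}<\eta.$$
So a distance initially below $\gamma$ is below $\eta$ at the start of every block and at time $n$. This is (ii).

*Step 4. Windows of level $l+1$.* Let $[a,b]$ be good of level at most $l+1$, with $b-a\ge n/2$. Let $q$ be its number of interior sites of level $l+1$. By goodness and Lemma 2.3(1), $q\le(b-a)/(100n)$.

We prove by induction on $q$ that the window is regular, that $(2)_{l+1}$ holds, and that
$$w(a,b)\le e^{-\Lambda(b-a)/3}(2/\gamma)^q.\tag{B.4}$$
Note that (B.4) implies
$$w(a,b)\le e^{-\Lambda(b-a)(1/3-3/100)}\le e^{-\Lambda(b-a)/4}.\tag{B.5}$$

For $q=0$ the claim follows from (B.3) and $(2)_l$. For $q\ge1$, choose an interior site $j$ of level $l+1$. By Lemma 2.3(1), the windows $[a,j]$ and $[j,b]$ are good. Each has length at least $100n$ and fewer than $q$ interior sites of level $l+1$.

By (B.5), their widths are at most $e^{-25\Lambda n}\le\gamma^4$. So Lemma A.3 applies. It shows that $[a,b]$ is regular and that
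$$w(a,b)\le(2/\gamma)\,w(a,j)\,w(j,b).$$
This gives (B.4). It also gives $(2)_{l+1}$, because $(2/\gamma)\,cK\le K^{4n}$.

Finally, (B.5) and (B.2) give $(1)_{l+1}$ for these windows. A good window of level at most $l+1$ that is shorter than $n/2$ has level at most $l$, and is covered by the induction hypothesis. ∎

## References

[A1] M.-C. Arnaud, The link between the shape of the irrational Aubry–Mather sets and their Lyapunov exponents, *Ann. of Math.* 174 (2011).

[A2] M.-C. Arnaud, Hyperbolicity for conservative twist maps of the 2-dimensional annulus, arXiv:1507.02905.

[AB] M.-C. Arnaud, P. Berger, The non-hyperbolicity of irrational invariant curves for twist maps and all that follows, arXiv:1411.7072.

[AA] S. Aubry, G. Abramovici, Chaotic trajectories in the standard map. The concept of anti-integrability, *Physica D* 43 (1990).

[AMB] S. Aubry, R. S. MacKay, C. Baesens, Equivalence of uniform hyperbolicity for symplectic twist maps and phonon gap for Frenkel–Kontorova models, *Physica D* 56 (1992).

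[Ba] V. Bangert, Mather sets for twist maps and geodesics on tori, *Dynamics Reported* 1 (1988).

[BC] M. Benedicks, L. Carleson, The dynamics of the Hénon map, *Ann. of Math.* 133 (1991).

[Bj] K. Bjerklöv, Dynamics of the quasi-periodic Schrödinger cocycle at the lowest energy in the spectrum, *Comm. Math. Phys.* 272 (2007).

[BJ] J. Bourgain, S. Jitomirskaya, Continuity of the Lyapunov exponent for quasiperiodic operators with analytic potential, *J. Stat. Phys.* 108 (2002).

[DL] D. Damanik, D. Lenz, A condition of Boshernitzan and uniform convergence in the multiplicative ergodic theorem, *Duke Math. J.* 133 (2006).

[F] A. Furman, On the multiplicative ergodic theorem for uniquely ergodic systems, *Ann. Inst. H. Poincaré Probab. Statist.* 33 (1997).

[G] D. Goroff, Hyperbolic sets for twist maps, *Ergodic Theory Dynam. Systems* 5 (1985).

[GS] M. Goldstein, W. Schlag, Hölder continuity of the integrated density of states for quasi-periodic Schrödinger equations and averages of shifts of subharmonic functions, *Ann. of Math.* 154 (2001).

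[GWYZ] L. Ge, Y. Wang, J. You, X. Zhao, Transition space for the continuity of the Lyapunov exponent of quasiperiodic Schrödinger cocycles, arXiv:2102.05175.

[HO] J. Hubbard, R. Oberste-Vorth, Hénon mappings in the complex domain II, in *Real and Complex Dynamical Systems*, Kluwer (1995).

[J] *Jacobi fields and Denjoy dynamics on Aubry–Mather sets*, arXiv:2612.10294.

[LC] P. Le Calvez, Les ensembles d'Aubry–Mather d'un difféomorphisme conservatif de l'anneau déviant la verticale sont en général hyperboliques, *C. R. Acad. Sci. Paris* 306 (1988).

[LTY] J. Liang, K. Tao, J. You, Discontinuity of Lyapunov exponent in spaces of quasiperiodic cocycles: Smoothness vs Arithmetic, arXiv:2510.24041.

[M] J. Mather, Existence of quasi-periodic orbits for twist homeomorphisms of the annulus, *Topology* 21 (1982).

[PY] J. Palis, J.-C. Yoccoz, Non-uniformly hyperbolic horseshoes arising from bifurcations of Poincaré heteroclinic cycles, *Publ. Math. IHÉS* 110 (2009).

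[W] L. Wang, Nondifferentiability on irrational invariant graphs of smooth area-preserving twist maps, arXiv:2611.16294.

[WY1] Y. Wang, J. You, Examples of discontinuity of Lyapunov exponent in smooth quasiperiodic cocycles, *Duke Math. J.* 162 (2013).

[WY2] Y. Wang, J. You, Quasi-periodic Schrödinger cocycles with positive Lyapunov exponent are not open in the smooth topology, arXiv:1501.05380.

[XZ] J. Xu, S. Zhang, Energy discontinuity of the Lyapunov exponent for quasiperiodic Schrödinger operators with Gevrey potentials, arXiv:2610.32623.

[Y] L.-S. Young, Lyapunov exponents for some quasi-periodic cocycles, *Ergodic Theory Dynam. Systems* 17 (1997).
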